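# The differentiable Lawson–Simons sphere theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed orientable $n$-manifold, $n\ge3$, immersed in a unit sphere with $|A|^2<2\sqrt{n-1}$ is diffeomorphic to the standard sphere. The codimension is arbitrary and the constant is sharp. The main tool is a time-dependent pinching condition for mean curvature flow which absorbs the normal curvature terms. For $n\ge20$, and for hypersurfaces, we also prove that the flow converges.

## 1. Introduction

Throughout, $M^n$ is closed, connected, and immersed in the unit sphere $\mathbb S^{n+d}$, with $n\ge3$ and $d\ge1$. Its second fundamental form is $A$, and $H=\operatorname{tr}A$.

Lawson and Simons [LS] proved in 1973 that if $M$ is orientable, $n\ge5$, and
$$|A|^2<2\sqrt{n-1},\tag{1}$$
then $M$ is homeomorphic to $S^n$. The constant is sharp: the product $S^{n-1}\times S^1\subset\mathbb S^{n+1}$ with principal curvatures $(n-1)^{-1/4}$ and $-(n-1)^{1/4}$ gives equality.

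Liu, Xu, Ye and Zhao [LXYZ] conjectured that (1) forces $M$ to be *diffeomorphic* to $S^n$, and that mean curvature flow takes $M$ to a round point or a totally geodesic sphere; see [LX1, Conjecture 2]. The diffeomorphism statement for $n=3$ is recorded in [LX1] as an open conjecture of Lawson and Simons.

**Previous results.** Xu and Zhao [XZ] proved the diffeomorphism statement for orientable $M$ with $n=4,5,6$. For $n\ge7$ they needed $|A|^2<2\sqrt2$. The best later constants that I know of are:

- $\frac{3n+3}{2n+6}\sqrt{n-1}$ for $n\ge6$, due to Lei and Xu [LX1];
- $\sqrt{2n}$ in high dimensions, due to Pu [P];
- $\frac95\sqrt{n-1}$ for hypersurfaces, due to Lei and Xu [LX2].

Each comes from a convergence theorem for the flow under a bound depending on $|H|$. We reach the sharp constant.

**Theorem A.** *If $M$ is orientable and satisfies (1), then $M$ is diffeomorphic to $S^n$.*

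The new cases are $n=3$ and all $n\ge7$. In these cases orientability is not needed. For $n\ge7$ the main step is the following.

**Theorem B.** *Let $n\ge7$ and assume (1). Then mean curvature flow is smooth on $[0,T_0)$, where*
$$T_0=\frac1{2n}\log\Big(1+\frac n{2\sqrt{n-1}}\Big),$$
*and the induced metric has positive isotropic curvature at all times close to $T_0$.*

**Theorem C.** *Suppose that either $n\ge20$ and $0<b_0\le\frac{11n}{25}$, or $d=1$ and $0<b_0<n$. If*
$$|A|^2<b_0+\frac{4(n-1)-b_0^2}{4(n-1)(n-b_0)}\,|H|^2,\tag{2}$$
*then mean curvature flow converges to a round point in finite time or to a totally geodesic sphere in infinite time. In both cases one may take $b_0=2\sqrt{n-1}$, and then (2) is (1).*

We do not prove convergence of the flow under (1) when $d\ge2$ and $n\le19$. Nor do we prove the stronger conjecture of [LXYZ], which has the optimal $|H|$-dependent bound.

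**Method.** In higher codimension, the normal curvature creates reaction terms that obstruct pinching conditions involving only $|A|$ and $|H|$. For surfaces, Baker and Nguyen [BN] control these terms by adding to $|A|^2$ a second quadratic quantity which detects the shape of $A$, and by computing the nonlinearity exactly.

We use this idea in all dimensions. Our second quantity is the squared norm of a projection of $A$ onto a subspace where the nonlinearity is exactly that of a hypersurface. We also let all the coefficients move with time. The last step of Theorem C follows the gradient estimate and blow-up argument of [BN], which goes back to [HS]. Frame-dependent quadratic conditions with fixed coefficients are used in Euclidean space by Chow [Chw].

**Quoted results.** Besides the standard theory of mean curvature flow [AB, Ba], we use the following.

- **(R1)** [LL] Real symmetric matrices $\Phi_\alpha$ satisfy
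$$\sum_{\alpha,\beta}\big(\langle\Phi_\alpha,\Phi_\beta\rangle^2+|[\Phi_\alpha,\Phi_\beta]|^2\big)\le\tfrac32\Big(\sum_\alpha|\Phi_\alpha|^2\Big)^2.$$
- **(R2)** A closed simply connected $n$-manifold, $n\ge7$, with positive isotropic curvature is diffeomorphic to $S^n$. This is the simply connected case of the connected sum classification, proved by Brendle [Br] for $n\ge12$, by Chen [Che] for $n\ge9$, and by Brendle and Tsiamis [BT] in all dimensions; see also [Cho]. Thus for $7\le n\le11$ Theorem A relies on these recent preprints. Theorems B and C do not use (R2).
- **(R3)** [Ha] Ricci flow shrinks a closed 3-manifold with $\operatorname{Ric}>0$ to a round point in finite time. In particular, the manifold is a spherical space form.
- **(R4)** If $|A|^2<\frac1{n-1}|H|^2+2$, then the conclusion of Theorem C holds. This is due to [Hu] for $d=1$ and to [Ba, BN] for $n\ge4$.

## 2. A moving pinching condition

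Put
$$m=n-1,\qquad \Phi=A-\tfrac1n g\otimes H,\qquad p=|\Phi|^2,\qquad z=\tfrac1n|H|^2,$$
so that $|A|^2=p+z$. In orthonormal frames, $\Phi$ is a tuple $(\Phi_\alpha)$ of traceless symmetric matrices. Define
$$\mathcal R(\Phi)_\alpha=\sum_\beta\big(\langle\Phi_\alpha,\Phi_\beta\rangle\Phi_\beta+[\Phi_\beta,[\Phi_\beta,\Phi_\alpha]]\big),\qquad N(\Phi)=\langle\Phi,\mathcal R(\Phi)\rangle .$$
Then $N$ is the left side of (R1), its commutator part is $|R^\perp|^2$, and its gradient is $4\mathcal R$.

Let $\eta$ be a unit normal with $H=|H|\eta$. A superscript $-$ denotes the part of a normal-valued tensor orthogonal to $\eta$. Put $P=|\Phi^-|^2$.

We write $\tau=2t$, use a prime for $d/d\tau$, and set $\mathcal L=\frac12(\partial_t-\Delta)$. The evolution equations in the sphere [BN, §2] give
$$(\nabla_t-\Delta)\Phi_\alpha=\mathcal R(\Phi)_\alpha+\tfrac1nH_\alpha\sum_\beta H_\beta\Phi_\beta-n\Phi_\alpha,\tag{3}$$
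$$\mathcal Lz=-\tfrac1n|\nabla H|^2+z(p-P+z+n).\tag{4}$$
The Codazzi inequality $|\nabla A|^2\ge\frac3{n+2}|\nabla H|^2$ gives
$$|\nabla\Phi|^2\ge\tfrac45\cdot\tfrac1n|\nabla H|^2.\tag{5}$$

Fix a subspace $U$ of the traceless symmetric $n\times n$ matrices. In a given tangent frame, write $\Phi=B+D$ with $B_\alpha\in U$ and $D_\alpha\perp U$. For $\nu=1-\theta\in(0,1]$ put
$$y=|B|^2,\qquad q=|D|^2,\qquad w=y+\nu q=\theta y+\nu p,$$
$$P_\nu=|B^-|^2+\nu|D^-|^2\ge\nu P,\qquad E=\langle B+\nu D,\mathcal R(\Phi)\rangle-wp .$$
The excess $E$ vanishes for hypersurfaces. Call a tangent frame *maximal* if it maximizes $y$ among the orthonormal frames at its point.

**Proposition 1.** *Let $\varepsilon\ge0$ and $K>0$. On a time interval starting at $0$, let $a$, $b>0$ and $\theta<1$ solve*
$$b'=b\big((1+\varepsilon)b-n\big),\quad a'=b+a\big((1+\varepsilon)b-2n\big),\quad\theta'=b(K+\theta),\quad\theta(0)=0.\tag{6}$$
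*Suppose that at each time, in maximal frames, $E\le w(\varepsilon w+Kq)$ and one of the following holds:*

*(i) $a\le0$;*

*(ii) $0<a\le\nu/4$ and $E\le3wP_\nu/\nu$.*

*If $p\le az+b$ initially, then $w\le az+b$ in every frame, throughout this interval, as long as the flow exists.*

*If $d=1$, the conclusion also holds with $\varepsilon=K=0$, so that $w=p$, assuming only $a\le\frac12$.*

*Proof.* Regard $Q=w-az-b$ as a function on the orthonormal frame bundle. Extend a given frame by parallel transport in time and along radial geodesics. At the base point, (3) gives
$$\mathcal Lw\le-\nu|\nabla\Phi|^2+wp+E+z(w-P_\nu)-nw-\theta'q .$$
In all cases $a\le\frac45\nu$, so by (5) the gradient terms in $\mathcal LQ$ are nonpositive. Using (4),
$$\mathcal LQ\le(b+Q)(p+z)-n(w+az)+E-z(P_\nu-aP)-\theta'q-a'z-b'.$$
By (6),
$$a'z+b'=bz+(1+\varepsilon)b(w-Q)-n(w+az-Q).$$
Since $p-w=\theta q$, we obtain
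$$\mathcal LQ\le\big(p+z+(1+\varepsilon)b-n\big)Q+E-b(\varepsilon w+Kq)-z(P_\nu-aP).\tag{7}$$

Suppose that $Q>0$ and the frame is maximal.

In case (i), $w\le b+Q$, so $E\le(b+Q)(\varepsilon w+Kq)$. Also $P_\nu-aP\ge0$.

In case (ii), write $w=(b+Q)+az$ and use both bounds for $E$. This gives
$$E\le(b+Q)(\varepsilon w+Kq)+3azP_\nu/\nu .$$
Moreover $3aP_\nu/\nu+aP\le4aP_\nu/\nu\le P_\nu$.

If $d=1$, then $E=P=P_\nu=0$ in every frame.

So in each case $\mathcal LQ\le CQ$, with $C$ uniform on a compact time interval. Take $\Lambda>C$. A positive maximum of $e^{-\Lambda\tau}Q$ over this interval would occur at a positive time, and in a maximal frame if $K>0$. There $\mathcal LQ\ge\Lambda Q$, a contradiction. ∎

## 3. Proof of Theorem B

Let $n\ge7$ and put
$$S_0=2\sqrt m,\qquad\varepsilon=\frac1{S_0},\qquad K=\begin{cases}1,&n=7,\\ S_0/5,&n\ge8.\end{cases}$$
Let $I$ be the $2\times2$ identity and $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Let $U$ be spanned by the orthonormal matrices
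$$\tfrac12\begin{pmatrix}I&0\\0&-I\end{pmatrix},\qquad\tfrac12\begin{pmatrix}0&I\\I&0\end{pmatrix},\qquad\tfrac12\begin{pmatrix}0&J\\J^T&0\end{pmatrix},$$
extended by zero to size $n\times n$. Then
$$y=\tfrac14|A_{11}+A_{22}-A_{33}-A_{44}|^2+|A_{13}+A_{24}|^2+|A_{14}-A_{23}|^2 .$$
By the Gauss equation, the isotropic curvature of the frame satisfies
$$\begin{aligned}&R_{1313}+R_{1414}+R_{2323}+R_{2424}-2R_{1234}\\&\quad=4+\langle A_{11}+A_{22},A_{33}+A_{44}\rangle-|A_{13}+A_{24}|^2-|A_{14}-A_{23}|^2\ \ge\ 4-y .\end{aligned}\tag{8}$$

**Lemma 2.** *For $\frac15\le\nu\le1$, in every frame, $E\le w(\varepsilon w+Kq)$.*

*Proof.* The three basis matrices anticommute, and each has square $\frac14\Pi$, where $\Pi$ is the projection onto $\mathbb R^4$. So for $X,Y\in U$ we have $XY+YX=\frac12\langle X,Y\rangle\Pi$, and hence
$$[X,[X,Y]]=|X|^2Y-\langle X,Y\rangle X.$$
This gives the exact identity
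$$\mathcal R(B)=|B|^2B .$$
In particular $E=0$ if $q=0$, so assume $q>0$. The identity also shows that the following polynomial has no linear term:
$$N(B+xD)=y^2+r_2x^2+r_3x^3+r_4x^4,\qquad r_4=N(D)\ge0 .$$

Put $h=\frac{1+\nu}2$ and $\rho=\frac{1+3\nu}{2(1+\nu)}\le1$. Apply $\frac14(\partial_s+\nu\partial_x)$ to $N(sB+xD)$ at $s=x=1$. This gives
$$\langle B+\nu D,\mathcal R(\Phi)\rangle=y^2+h(r_2+\rho r_3)+\nu r_4 .$$
Let $x\ge\rho$. Apply (R1) to $B\pm xD$ and average with weights $\frac12(1\pm\rho/x)$:
$$y^2+x^2(r_2+\rho r_3+x^2r_4)\le\tfrac32(y+x^2q)^2 .$$
We have $hx^2-\nu\ge h\rho^2-\nu=\frac{(1-\nu)^2}{8(1+\nu)}\ge0$ and $wp=y^2+2hyq+\nu q^2$. Therefore
$$E\le E_x:=\frac h{2x^2}y^2+hyq+\Big(\frac32hx^2-\nu\Big)q^2\qquad\text{for all }x\ge\rho .\tag{9}$$

*Case 1: $y\ge\sqrt3\rho^2q$.* Take $x^2=y/(\sqrt3q)$ and put $k=(1+\sqrt3)h<3$. Then
$$E_x=kyq-\nu q^2=kwq-\nu(1+k)q^2 .$$
This is at most $\varepsilon w^2+Kwq$ provided that
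$$(k-K)_+^2\le4\varepsilon\nu(1+k).\tag{10}$$
For $n=7$ we have $4\varepsilon>0.81$. For $n\ge8$ we have $4\varepsilon K=0.8$ and $K>1.05$, and the function $K\mapsto K(k-K)_+^2$ is nonincreasing for $K\ge1$. So (10) follows from the two inequalities in the table. In each, the left side minus the right side is a convex quadratic in $\nu$, so it suffices to check the endpoints. Left sides are rounded up and right sides down.

| Inequality | $\nu=1/5$ | $\nu=1$ |
|---|---|---|
| $(k-1)^2\le0.81\,\nu(1+k)$ | $0.409<0.427$ | $3<3.022$ |
| $1.05\,(k-1.05)^2\le0.8\,\nu(1+k)$ | $0.365<0.422$ | $2.971<2.985$ |

*Case 2: $0\le y\le\sqrt3\rho^2q$.* Take $x=\rho$. For fixed $q$, the expression $E_\rho-\varepsilon w^2-Kwq$ is convex in $y$, because $h/(2\rho^2)\ge0.3>\varepsilon$. It is nonpositive at $y=\sqrt3\rho^2q$ by Case 1. At $y=0$, since $K\ge1$, it is at most
$$\Big(\frac32h\rho^2-2\nu\Big)q^2=-\frac{(5\nu-1)(\nu+3)}{16(1+\nu)}\,q^2\le0 .$$
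So it is nonpositive on the whole interval. ∎

*Proof of Theorem B.* Choose $b(0)$ with $\max|A|^2<b(0)<S_0$, and set $a(0)=-b(0)/S_0$. Initially $p\le b-z\le az+b$. Solve (6), and put $\tau_0=2T_0$, so that $e^{n\tau_0}=1+n/S_0$.

Let $\bar b$ solve the first equation of (6) with $\bar b(0)=S_0$. Then
$$\frac1{\bar b}=\frac{1+\varepsilon}n+\Big(\frac1{S_0}-\frac{1+\varepsilon}n\Big)e^{n\tau},\qquad\frac1{\bar b(\tau_0)}=\frac n{S_0^2}-\frac\varepsilon{S_0}=\frac14 .$$
Hence $0<b<\bar b$ on $[0,\tau_0]$, and $b(\tau_0)<4$. Next, $(a/b)'=1-na/b$, so
$$\frac ab=\frac1n-\Big(\frac1n+\frac1{S_0}\Big)e^{-n\tau}<0\qquad\text{on }[0,\tau_0).$$

It remains to bound $\theta=K\big(\exp\int_0^\tau b-1\big)$. We have
$$(1+\varepsilon)\int_0^{\tau_0}\bar b\,d\tau=n\tau_0+\log\frac4{S_0}=2\log(1+2\varepsilon),$$
and therefore $\theta\le K\big((1+2\varepsilon)^{2/(1+\varepsilon)}-1\big)$. For $n=7$ this is less than $1.41^{5/3}-1<\frac45$. For $n\ge8$ we use
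$$\frac{(1+2\varepsilon)^2}{1+4\varepsilon}=1+\varepsilon\frac{4\varepsilon}{1+4\varepsilon}\le1+\varepsilon\log(1+4\varepsilon)\le(1+4\varepsilon)^\varepsilon,$$
which gives $\theta\le4\varepsilon K=\frac45$. Thus $\nu\ge\frac15$ on $[0,\tau_0]$.

Lemma 2 and Proposition 1(i) now give $w\le az+b$ for $\tau<\tau_0$, as long as the flow exists. In particular $z\le b/|a|$ and $p\le5b$. The curvature therefore cannot blow up before $\tau_0$, so the flow exists for $\tau\in[0,\tau_0)$. For $\tau$ near $\tau_0$ we have $y\le w\le b<4$ in every frame, and (8) completes the proof. ∎

## 4. Proof of Theorem A

The cases $n=4,5,6$ are in [XZ]. Assume (1). In an orthonormal frame put $\chi=\sum_{j\ge2}|A_{1j}|^2$. Then
$$\Big|\Big\langle A_{11},\sum_{j\ge2}A_{jj}\Big\rangle\Big|\le\frac{\sqrt m}2\sum_j|A_{jj}|^2\le\frac{\sqrt m}2(|A|^2-2\chi)<m-\sqrt m\,\chi .$$
The Gauss equation gives
$$\operatorname{Ric}(e_1,e_1)=m+\Big\langle A_{11},\sum_{j\ge2}A_{jj}\Big\rangle-\chi>(\sqrt m-1)\chi .\tag{11}$$
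By Theorem B and (R2) for $n\ge7$, and by (R3) for $n=3$, it suffices to show that $M$ is simply connected.

Suppose it is not. Let $\gamma$ be a shortest noncontractible closed geodesic, with length $L$ and unit tangent $e_1$. Let $e_2,\dots,e_n$ be parallel along $\gamma$. As vectors in $\mathbb R^{n+d+1}$ they satisfy $\dot e_j=A_{1j}$, where the dot is the arclength derivative. The index form of $\gamma$ is nonnegative.

### The case $n\ge7$

This is the argument of [LS]. For $v\in\mathbb R^{n+d+1}$, the field $\sum_{j\ge2}\langle v,e_j\rangle e_j$ is periodic. Summing its index form over an orthonormal basis of vectors $v$ gives $\int_\gamma(\chi-\operatorname{Ric}(e_1,e_1))$. This is negative by (11), a contradiction.

### The case $n=3$

By (R3), $M$ is a three-dimensional spherical space form, hence orientable. The holonomy of $\gamma$ on $e_1^\perp$ is thus a rotation by an angle $\vartheta\in[0,\pi]$. A bar denotes the average along $\gamma$. We prove four inequalities.

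**Stability.** Rotating $e_2,e_3$ at constant speed $\vartheta/L$ produces two periodic orthonormal fields. Adding their index forms gives
$$\overline{\operatorname{Ric}(e_1,e_1)}\le2\vartheta^2/L^2 .\tag{12}$$

**Length.** Inequality (12) holds for a shortest noncontractible geodesic of any metric on $M$. We apply it along Ricci flow, in the spirit of [BBEN].

The length $L(t)$ of such a geodesic is locally Lipschitz. Where it is differentiable, comparison with a fixed minimizer gives
$$\frac{dL}{dt}=-\int_\gamma\operatorname{Ric}(e_1,e_1)\ge-\frac{2\pi^2}L.$$
By (R3), $L(t)\to0$ at the extinction time $T$. Hence $L(0)^2\le4\pi^2T$. The inequality $(\partial_t-\Delta)\operatorname{scal}\ge\frac23\operatorname{scal}^2$ gives $T\le3/(2\min\operatorname{scal}(0))$. Initially $\operatorname{scal}=6+|H|^2-|A|^2>6-2\sqrt2$. So for the induced metric,
$$4\pi^2/L^2>\tfrac23(6-2\sqrt2).\tag{13}$$

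**Bending.** In $\mathbb R^{d+4}$, the vector $\dot\gamma$ has mean zero and $\ddot\gamma=A_{11}-\gamma$. Wirtinger's inequality gives
$$1+\overline{|A_{11}|^2}\ge4\pi^2/L^2 .\tag{14}$$

**Twisting.** This is an isoholonomic inequality; compare [M]. Let $\zeta=(e_2+ie_3)/\sqrt2\in\mathbb C^{d+4}$, with $e_2,e_3$ ordered so that $\zeta(s+L)=e^{i\vartheta}\zeta(s)$. Expand
$$\zeta=\sum_{j\in\mathbb Z}c_je^{i\omega_js},\qquad\omega_j=(\vartheta+2\pi j)/L .$$
Since $|\zeta|=1$ and $\dot\zeta$ is normal to $M$, we have $\sum|c_j|^2=1$ and $\sum\omega_j|c_j|^2=0$. Also $|\dot\zeta|^2=\chi/2$. Summing $(\omega_j-\omega_0)(\omega_j-\omega_{-1})|c_j|^2\ge0$ over $j$ gives
$$\bar\chi\ge2\vartheta(2\pi-\vartheta)/L^2 .\tag{15}$$

**Conclusion.** By (11), (12) and (15), $\vartheta^2>(\sqrt2-1)\vartheta(2\pi-\vartheta)$. Thus $(2-\sqrt2)\pi<\vartheta\le\pi$, and so $\vartheta(2\pi-\vartheta)>(2\sqrt2-2)\pi^2$. Now (13)–(15) give
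$$2\sqrt2>\overline{|A_{11}|^2}+2\bar\chi>(2\sqrt2-1)\frac{4\pi^2}{L^2}-1>\frac{28\sqrt2-31}3 .$$
This says $31>22\sqrt2$, that is, $961>968$. The contradiction proves Theorem A. ∎

## 5. Proof of Theorem C

Now let $U$ be the line spanned by $\operatorname{diag}(m,-1,\dots,-1)$. Then $y=\frac nm|\Phi(e_1,e_1)|^2$. Its maximum over frames is, up to a factor, the quantity that Gauchman [G] used for minimal submanifolds.

**Lemma 3.** *If $n\ge11$ and $\frac19\le\nu\le1$, then in a maximal frame $E\le wq$ and $E\le3wP_\nu/\nu$.*

*Proof.* First take any orthonormal normal frame. Put $s=|\Phi_1|^2$ and $u=p-s$. Let $\delta$ be the difference between the largest and smallest eigenvalues of $\Phi_1$, so that $\delta^2\le2s$. Diagonalize $\Phi_1$ and split each $\Phi_\beta$, $\beta\ge2$, into diagonal and off-diagonal parts. This gives
$$\langle\Phi_1,\Phi_\beta\rangle^2+|[\Phi_1,\Phi_\beta]|^2\le\max(s,\delta^2)|\Phi_\beta|^2 .$$
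Applying (R1) to $(\Phi_\beta)_{\beta\ge2}$, we get
$$N-p^2\le2(\delta^2-s)_+u+\tfrac12u^2\le2pu.\tag{16}$$
Taking $\eta$ as the first normal, we obtain in particular
$$N-p^2\le2pP.\tag{17}$$

We may assume $\Phi\ne0$. Now choose the first normal $\xi$ so that $\Phi(e_1,e_1)=\lambda_1\xi$ with $\lambda_1>0$. By maximality, after rotating $e_2,\dots,e_n$, we have $\Phi_1=\operatorname{diag}(\lambda_1,\dots,\lambda_n)$ with $|\lambda_j|\le\lambda_1$. Put
$$\mu=-\min_j\lambda_j,\qquad \kappa^2=s-y=\sum_{j\ge2}(\lambda_j+\lambda_1/m)^2,\qquad\kappa\ge0.$$
Then $q=\kappa^2+u$. The numbers $\lambda_j+\lambda_1/m$, $j\ge2$, sum to zero, so $\mu\le\lambda_1/m+\kappa\sqrt{(m-1)/m}$. Using $\delta=\lambda_1+\mu$ and $n(m-1)<m^2$, we find
$$\delta^2-s\le\frac ym+2\kappa\sqrt y,\qquad\frac nm\lambda_1\mu\le\min\Big(y,\ \frac ym+\kappa\sqrt y\Big).\tag{18}$$
Moreover,
$$\langle B,\mathcal R(\Phi)\rangle=\frac nm\lambda_1\Big(s\lambda_1+2\sum_{\beta,j\ge2}(\lambda_1-\lambda_j)(\Phi_\beta)_{1j}^2\Big)\le yp+\frac nm\lambda_1\mu u .$$
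Since $B+\nu D=\theta B+\nu\Phi$, it follows that
$$E\le\theta\,\tfrac nm\lambda_1\mu u+\nu(N-p^2).\tag{19}$$

*First bound.* By (16), (18) and (19),
$$E\le u\Big(\frac{1+\nu}my+(1+3\nu)\kappa\sqrt y+\frac\nu2u\Big).$$
Here $\frac{1+\nu}m\le\frac15$ and $1+3\nu\le4\sqrt\nu$. Write $u=xq$ and $\kappa^2=(1-x)q$ with $x\in[0,1]$. By the arithmetic–geometric mean inequality,
$$E\le q\Big(\frac y5+4x\sqrt{(1-x)\,y\,\nu q}+\frac{x^2}2\nu q\Big)\le q\Big(y+x^2\big(\tfrac{11}2-5x\big)\nu q\Big).$$
The maximum of $x^2(\frac{11}2-5x)$ on $[0,1]$ is $\frac{1331}{1350}<1$. Hence $E\le wq$.

*Second bound.* Let $\psi$ be the angle between $\xi$ and $\eta$. Then $|B^-|=\sqrt y\sin\psi$. The part of $D$ orthogonal to $\xi$ has norm $\sqrt u$, so $\sqrt u\le\sqrt q\sin\psi+|D^-|$. By Cauchy–Schwarz,
$$yu\le\big(\sqrt q\,|B^-|+\sqrt y\,|D^-|\big)^2\le wP_\nu/\nu .$$
Finally, (17)–(19) give $E\le yu+2\nu pP\le3wP_\nu/\nu$, since $\nu p\le w$ and $\nu P\le P_\nu$. ∎

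### Step 1: pinching

By compactness, there is a positive $\Gamma<4m$ such that initially
$$|A|^2\le b_0+\frac{1-b_0^2/\Gamma}{n-b_0}|H|^2.$$
Take $\varepsilon=0$ and $b(0)=b_0$ in (6). Then $b$ decreases to $0$, and
$$a=\frac{n(1-b^2/\Gamma)}{n-b}-1$$
solves the second equation of (6). Initially $p\le az+b$, and $a\to0$ as $\tau\to\infty$. The identity
$$\frac{n(1-b^2/(4m))}{n-b}-1=\frac1m-\frac{n(b-2)^2}{4m(n-b)}$$
and the inequality $\Gamma<4m$ show that $a\le a_*$ at all times, for some constant $a_*\in(0,1/m)$.

If $d=1$, take $K=0$. Then $\nu=1$ and $a<\frac12$.

Otherwise $n\ge20$, and we take $K=1$. Then $1+\theta=\frac{n-b}{n-b_0}\le\frac{25}{14}$, so
$$\nu\ge\tfrac3{14}>\tfrac4{19}>4a_*.$$

In either case, Proposition 1 (with Lemma 3 when $d\ge2$) gives
$$\max(y,\nu p)\le w\le az+b\le a_*z+b_0\tag{20}$$
in every frame, on the maximal time interval $[0,T)$.

By (R4), it suffices to find one time at which $p<z/m+2$ everywhere. If $T=\infty$, this follows from (20), because $a,b\to0$. So assume $T<\infty$.

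From now on $C$ and $c$ denote positive constants depending on the initial immersion. By (20), $p\le z/2+C$, and $p\le z/4+C$ if $d\ge2$. Since $|A|$ is unbounded, so is $z$.

### Step 2: derivative estimates

Let $G=\frac23z-p+C_0$, with $C_0$ so large that $G$ is comparable to $1+|A|^2$. Write $\square=\partial_t-\Delta$. By (3)–(5),
$$\square G\ge c|\nabla A|^2-CG^2.$$
The standard derivative equations give
$$\square|\nabla A|^2\le-2|\nabla^2A|^2+CG|\nabla A|^2,$$
$$\square|\nabla^2A|^2\le-2|\nabla^3A|^2+CG|\nabla^2A|^2+CG^{1/2}|\nabla A|^2|\nabla^2A| .$$

For $v=|\nabla A|^2/G$, Cauchy–Schwarz gives $\langle\nabla G,\nabla v\rangle\le|\nabla^2A|^2$. Hence $\square v\le CGv-cv^2$. So $f_1=v/G$ satisfies
$$\square f_1\le\tfrac2G\langle\nabla G,\nabla f_1\rangle+Gf_1(C-cf_1),$$
and $f_1$ is bounded by the maximum principle. In particular $|\nabla G|\le CG^{3/2}$.

Put $f_2=|\nabla^2A|^2/G^3$. Absorbing the cross terms by Young's inequality, we get
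$$\square f_1\le G(C-f_2),\qquad\square f_2\le CG(1+f_2).$$
For large $\Lambda$, the function $f=f_2+\Lambda f_1$ satisfies $\square f\le G(C-f)$, so it is bounded too. Therefore
$$|\nabla z|\le C(1+z)^{3/2},\qquad|\partial_tz|\le C(1+z)^2 .\tag{21}$$

### Step 3: blow-up

Let $\sigma=\limsup p/z$ as $z\to\infty$ in spacetime. Then $\sigma\le\frac12$, and $\sigma\le\frac14$ if $d\ge2$. We claim that $\sigma=0$.

Choose spacetime points at which $z\to\infty$ and $p/z\to\sigma$. Rescale parabolically so that $z=1$ at these points. By (21), $z$ is bounded above and away from zero on backward parabolic neighbourhoods of a fixed size. Interior estimates give a smooth local limit flow in Euclidean space. It satisfies $z>0$, $y\le a_*z$ in every frame, and $p\le\sigma z$, with $p=\sigma z$ at the base point.

The Euclidean versions of (3) and (4), together with (5) and (17), give
$$\begin{aligned}\mathcal L(p-\sigma z)&\le(p+z)(p-\sigma z)-c|\nabla A|^2+\big(2p-(1-\sigma)z\big)P\\&\le-c|\nabla A|^2-\tfrac14zP .\end{aligned}$$
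Here we used that either $\sigma\le\frac14$ or $P=0$. By the strong maximum principle, $p=\sigma z$, $\nabla A=0$ and $P=0$ on the limit.

Thus $A=A_\eta\otimes\eta$ with $A_\eta$ parallel. The bound $y<z/m$ says that $|\Phi(e,e)|<|H|/n$ for every unit vector $e$. So the eigenvalues $\ell_i$ of $A_\eta$ are positive. The Ricci identity and the Gauss equation give $\ell_i\ell_j(\ell_i-\ell_j)=0$. Hence the limit is umbilic, and $\sigma=0$.

Finally, rescale to $z=1$ at points $(x_j,t_j)$, with $t_j\to T$, at which $z$ attains its maximum over $M\times[0,t_j]$. A subsequence of the time-$t_j$ slices converges smoothly, in the pointed sense, to a complete Euclidean submanifold. Since $\sigma=0$, for every $\epsilon>0$ the original flow satisfies $p\le\epsilon z+C_\epsilon$. So the limit has $p\equiv0$, and $z=1$ at its base point. It is therefore a round sphere.

Since the limit is compact and $M$ is connected, the convergence is global. Thus $p<z/m$ on all of $M$ at time $t_j$ for large $j$, and (R4) completes the proof. ∎
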